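\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\x}{\times}
\newcommand{\ox}{\otimes}
\newcommand{\iso}{\cong}
\newcommand{\bd}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\fS}{\mathfrak S}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{On the rational homotopy types of compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct compact complex manifolds, simply connected or not, with any prescribed fundamental group and any prescribed rational homotopy type up to a given degree.
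\end{abstract}

\maketitle

\section{Introduction}

A compact K\"ahler manifold is formal \cite{DGMS}. Once the K\"ahler condition is dropped, the fundamental group is no longer restricted at all: by a theorem of Taubes \cite{Ta}, every finitely presented group is the fundamental group of a compact complex manifold.

Much less is known about the higher homotopy. Fern\'andez and Mu\~noz \cite{FM1} showed that non-formal simply connected compact manifolds exist in every dimension from $7$ on. Non-formal simply connected examples have since been found among symplectic $8$--manifolds \cite{FM2}, manifolds with holonomy $G_2$ or $\mathrm{Spin}(7)$ \cite{MM,Ba}, and complex manifolds \cite{DS,RO}. Behind such examples lies the question of which rational homotopy types a given geometric structure allows. For almost complex structures it is answered in \cite{Mi}. For integrable ones, the simply connected examples come from special families, and to our knowledge it has been open whether some restriction holds for all of them.

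We prove that there is none in any fixed range of degrees. {\em For every finite connected complex $K$ and every $k\geq 2$, there are a compact complex manifold $M$ and a map $M\to K$ inducing isomorphisms on $\pi_1$ and on $\pi_j\ox\QQ$ for $2\leq j\leq k$} (Theorem \ref{thm:main}). Thus every simply connected minimal algebra of finite type, with its cup products and Massey products, is realized up to any given degree by a simply connected compact complex manifold. Some of these manifolds do not have the rational homotopy type of any smooth algebraic variety, compact or not.

As in \cite{FM1}, we start from an aspherical model and then kill its fundamental group. We first write $K$, up to homotopy, as the quotient of a contractible complex by a hyperbolic group $\G$ with torsion, so that $\G$ has the rational cohomology of $K$. An Anosov representation of $\G$ gives a proper action on a highly connected complex manifold. The quotient has singularities, and resolving them kills the unwanted part of the fundamental group. In general it also creates new cohomology. The main point is to arrange that the singular locus has itself the rational cohomology of $K$. The new classes then disappear, in the required range, on passing to a $\CC^*$--bundle. A Calabi--Eckmann quotient \cite{CE} makes the result compact.

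Panov and Petrunin \cite{PP} reproved the theorem of Taubes by resolving twistor spaces of hyperbolic orbifolds, and this is the closest earlier construction. The realization of finite complexes as quotients of contractible complexes by discrete groups is due to Leary and Nucinkis \cite{LN}, and for hyperbolic groups to Januszkiewicz and \'Swi\c{a}tkowski \cite{JS}; we need a cubical version, which we deduce from a theorem of Otto \cite{Ot}. Compact complex quotients of domains in flag manifolds by Anosov groups come from \cite{GW,KLP} and are studied in \cite{DuS}. Their cohomology contains that of the flag manifold, which we have to remove. Our method does not control torsion, and the dimension of $M$ is much bigger than $k$.

\section{The hyperbolic group}

Fix a finite connected complex $K$. We first thicken it to a union of cubes. Triangulate $K$ with $n$ vertices, and identify it with the set of points of $[0,1]^n$ whose support is a simplex of $K$ and which have some coordinate equal to $1$. This is a union of faces of the cube. Let $Q\subset[0,6]^n$ be its preimage under the map $[0,6]^n\to[0,1]^n$ which collapses $[0,2]$ and $[4,6]$ in each coordinate. The fibers are cubes, so $Q\simeq K$. The set $Q$ is a union of {\em blocks}, that is, products of the intervals $[0,2]$, $[2,4]$, $[4,6]$. A block of $Q$ stays in $Q$ when a factor $[2,4]$ is replaced by one of the other two intervals.

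Let $\cC$ be the set of unit cubes of the integer lattice contained in $Q$. The functions $y_i=\mathrm{dist}(x_i,2\ZZ)$ identify each of them with $[0,1]^n$. For $q\in\cC$, let $r_i(q)$ be the neighbor of $q$ across the facet $y_i=1$, which lies in the same block. Let $s_i(q)$ be its neighbor across the facet $y_i=0$ if this belongs to $\cC$, and put $s_i(q)=q$ otherwise. These permutations of $\cC$ have order at most $2$, and $r_i$ commutes with $r_j$ and $s_j$ for $j\neq i$. Moreover,
\begin{equation}\label{eqn:normal}
\parbox{0.82\textwidth}{the cubes containing a given point $x\in Q$ form one orbit of the group generated by the $r_i$ with $y_i(x)=1$ and the $s_i$ with $y_i(x)=0$.}
\end{equation}
This is clear inside one block. From any block of $Q$ containing $x$, we reach the unique block containing $x$ with fewest factors $[2,4]$ by crossing facets through $x$, without leaving $Q$.

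If a group $G$ is generated by distinct involutions $s_1,\dots,s_n$, write $G_I=\la s_i\mid i\in I\ra$. A {\em coset cycle\/} of length $p\geq2$ is a family $(g_j,I_j)$, $j\in\ZZ/p$, such that
$$
 g_{j+1}\in g_jG_{I_j},\qquad g_jG_{I_{j-1}\cap I_j}\cap g_{j+1}G_{I_j\cap I_{j+1}}=\emptyset .
$$
Otto \cite{Ot} proved that any finite group generated by $n$ distinct involutions is a quotient, generator by generator, of a finite such group with no coset cycles of length below a prescribed bound. Apply this to the subgroup of $\mathrm{Sym}(\cC)\x(\ZZ/2)^n$ generated by the pairs formed by $s_i$ and the $i$-th basis vector. We get a finite group $G=\la s_1,\dots,s_n\ra$ acting on $\cC$, with no coset cycles of length $2$, $3$ or $4$.

\begin{lem}\label{lem:cubes}
There is a group $\G_1$, with a torsion-free subgroup of finite index, acting properly on a Gromov hyperbolic $\mathrm{CAT}(0)$ cube complex $X_1$, such that $X_1/\G_1\iso Q$ and each cube is fixed pointwise by its stabilizer.
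\end{lem}

\begin{proof}
The absence of cycles of length $2$ means that $G_I\cap G_J=G_{I\cap J}$. Thus two cosets of subgroups $G_I$ are disjoint or meet in a coset of the same kind. Suppose that in a cyclic family of such cosets $C_j$ any two consecutive ones meet, but no three consecutive ones do. Choosing $g_j\in C_{j-1}\cap C_j$ gives a coset cycle. Hence three pairwise intersecting cosets have a common element, and by induction the same holds for any number of them.

Put $G^i=\la s_j\mid j\neq i\ra$, and let $L$ be the nerve of the family of all cosets $gG^i$. By the above, $L$ is a flag complex with no induced $4$--cycle. So the right-angled Coxeter group $W$ with nerve $L$ is hyperbolic \cite{Da}. Its Davis complex is the $\mathrm{CAT}(0)$ cube complex
$$
 X_1=(W\x C)/\!\sim,\qquad C=\bigcup_{S\in L}[0,1]^S,
$$
where $(w,y)\sim(w',y)$ if $w^{-1}w'$ lies in the group generated by the vertices $u$ with $y_u=1$.

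The group $\Pi=W\rtimes G$ acts on $X_1$. The cube $[0,1]^n$ corresponding to the simplex $\{G^1,\dots,G^n\}$ is a strict fundamental domain. Write $r_i$ for the generator of $W$ given by the vertex $G^i$. Since $G_I\cap G_J=G_{I\cap J}$, the stabilizer of $y\in[0,1]^n$ is generated by the $r_i$ with $y_i=1$ and the $s_i$ with $y_i=0$.

Let the vertex $gG^i$ act on $\cC$ as $gr_ig^{-1}$. This is well defined because $G^i$ commutes with $r_i$, and adjacent vertices act by commuting permutations. So the action of $G$ on $\cC$ extends to $\Pi$. It is transitive, by \eqref{eqn:normal} and the connectedness of $Q$. Let $\G_1$ be the stabilizer of an element of $\cC$. Then $X_1/\G_1$ is obtained from $\cC\x[0,1]^n$ by the identifications described in \eqref{eqn:normal}, so it is $Q$. Finally, $\G_1$ is commensurable with the Coxeter group $W$, hence virtually torsion-free.
\end{proof}

We now enlarge $\G_1$ so that a single conjugacy class of involutions accounts for all the stabilizers. Denote the symmetric group by $\fS_\ell$.

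\begin{lem}\label{lem:group}
There are a hyperbolic group $\G$ acting properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex $X$, each cube being fixed pointwise by its stabilizer, a homomorphism $\phi:\G\to\fS_\ell$, and an involution $\s\in\G$ with conjugacy class $\Sigma$, such that:
\begin{enumerate}
\item[(a)] $X/\G\simeq K$;
\item[(b)] $\ker\phi$ is torsion-free, and $\Sigma$ is the set of elements of finite order whose image is a transposition;
\item[(c)] for every $x\in X$, the set $\Sigma\cap\G_x$ is exactly one conjugacy class of the stabilizer $\G_x$;
\item[(d)] the normal subgroup $\Delta$ generated by $\Sigma$ contains every $\G_x$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a homomorphism with torsion-free kernel from $\G_1$ to the alternating group on $\{3,\dots,\ell\}$, for some $\ell$. Extend it to $\phi:\la\s\ra\x\G_1\to\fS_\ell$ by $\phi(\s)=(1\,2)$, and let $\s$ act trivially on $X_1$. Let $x_1,\dots,x_p$ represent the $\G_1$--orbits of vertices of $X_1$, and let $A_i\subset\G_1$ be their stabilizers.

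Let $\G$ be obtained from $\la\s\ra\x\G_1$ by amalgamating, for each $i$, a copy of $\fS_\ell$ along the subgroup $\la\s\ra\x A_i$, embedded by $\phi$. Extend $\phi$ by the identity on each copy. Let $X$ be the corresponding tree of spaces. It consists of copies of $X_1$ and of points with stabilizer $\fS_\ell$, joined by edges attached at the translates of the $x_i$. Then $X$ is a hyperbolic $\mathrm{CAT}(0)$ cube complex, and $X/\G$ is $Q$ with $p$ segments attached by one end. This gives (a).

Every stabilizer is conjugate either to one of the copies of $\fS_\ell$, or to $\la\s\ra\x A$ with $A$ contained in some $A_i$. In both cases $\phi$ is injective on it. The elements mapped to transpositions are the conjugates of $\s$ in $\fS_\ell$ in the first case, and $\s$ alone in the second. As every element of finite order fixes a point of $X$, we get (b) and (c). The transpositions generate $\fS_\ell$, which gives (d).
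\end{proof}

We write $\sgn:\G\to\{\pm1\}$ for the composition of $\phi$ with the sign.

\section{The complex manifold}

Fix $k\geq2$ and put $c=k+1$. Codimensions are complex unless otherwise stated.

By \cite{DFWZ}, a hyperbolic group acting properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex has a projective Anosov representation in some $\SL(d,\RR)$. Let $V=\CC^d$ be the complexification of such a representation of $\G$. The Anosov condition means that the ratio $\mu_1(\g)/\mu_2(\g)$ of the two largest singular values is bounded below by an exponentially growing function of the word length of $\g$ \cite{BPS}. It provides equivariant continuous limit maps, which assign to each $x\in\bd\G$ a line $\xi(x)\subset V$ and a hyperplane $\eta(x)\supset\xi(x)$. Since $\mu_1\geq(\mu_1/\mu_2)^{1/2}$, adding trivial summands to $V$ preserves the Anosov condition. So we may assume that $d>2v+1$, where $v$ is the multiplicity of $-1$ as an eigenvalue of $\s$. Put
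$$
 V'=\CC^{\,d-1-v}\oplus\sgn^{\oplus v},
$$
with $\G$ acting trivially on the first summand. Then $V\iso\CC\oplus V'$ as representations of $\la\s\ra$.

Set
$$
 m=2c,\qquad h=c+d,\qquad t=(d+2)m+d .
$$
Let $U$ be the sum of $t$ copies of the permutation representation $\CC^\ell$, on which $\G$ acts through $\phi$. Let $E$ be the tautological bundle of the Grassmannian $\Gr=\Gr_m(U)$, and consider the $\G$--equivariant holomorphic bundle
$$
 \cW=(V\ox E)\oplus(V'\ox U/E)
$$
over $\Gr$. Call its rank $r$. The second summand is chosen so that, as smooth $\la\s\ra$--equivariant bundles,
\begin{equation}\label{eqn:split}
 \cW\iso E\oplus(V'\ox U).
\end{equation}
This will cancel the topology of the flag manifold against that of the Grassmannian.

Let $Z\to\Gr$ be the bundle of complete flags $F=(F_1\subset\dots\subset F_r)$ in $\cW$. For $x\in\bd\G$ we have subbundles
$$
 A_x=\xi(x)\ox E\ \subset\ B_x=(\eta(x)\ox E)\oplus(V'\ox U/E)
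$$
of ranks $m$ and $r-m$. Say that $(E,F)\in Z$ is {\em bad\/} if there are $x\in\bd\G$ and $j$ with
$$
 F_j\cap A_x\neq0\qquad\text{and}\qquad F_j\subset B_x .
$$
The points which are not bad form a $\G$--invariant open set $\Omega\subset Z$.

\begin{lem}\label{lem:domain}
The action of $\G$ on $\Omega$ is properly discontinuous and cocompact.
\end{lem}

\begin{proof}
It is enough to treat $\G_0=\ker\phi$, which acts trivially on $U$, $\Gr$ and $V'$. Local trivializations of $E$ and $U/E$ show that $\Omega\to\Gr$ is a locally trivial bundle of $\G_0$--spaces. As $\Gr$ is compact, we only need to consider one fiber.

There $\G_0$ acts on $(V\ox\CC^m)\oplus\CC^{r-dm}$, trivially except on $V$. The ratio of the $m$-th and $(m+1)$-th singular values is $\mu_1/\max(\mu_2,1)$, which grows exponentially. So $\G_0\subset\SL(r,\CC)$ is Anosov for the flags of type $(m,r-m)$, and its limit flags are the $A_x\subset B_x$.

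We use the following theorem of Kapovich, Leeb and Porti \cite{KLP}. Let $I$ be a set of relative positions of a complete flag with respect to a flag of this type. Suppose that $I$ is closed under degeneration, and that for each position $w$ it contains exactly one of $w$ and $w_0w$, where $w_0$ is the longest element of the Weyl group. Then $\G_0$ acts properly discontinuously and cocompactly on the set of complete flags whose position with respect to every limit flag lies outside $I$.

The position of $F$ with respect to $A\subset B$ is a word of length $r$. Its $j$-th letter is $\mathsf a$ if $F_j\cap A\neq F_{j-1}\cap A$, it is $\mathsf c$ if $F_j+B\neq F_{j-1}+B$, and it is $\mathsf b$ otherwise. The letters $\mathsf a$ and $\mathsf c$ occur $m$ times each, and $w_0$ interchanges them. Our condition is closed, and it says that the first $\mathsf a$ comes before the first $\mathsf c$. So the theorem applies.
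\end{proof}

Let $\bar P\to Z$ be the principal $T=(\CC^*)^r$--bundle whose points are the triples $(E,F,e)$, where $e=(e_1,\dots,e_r)$ and $0\neq e_j\in F_j/F_{j-1}$. Let $P\subset\bar P$ be the part over $\Omega$. We denote the eigenspaces of $\s$ by subscripts $\pm$, and put
$$
 r_\pm=c+\dim(V'\ox U)_\pm .
$$
Then $r_++r_-=r$ and $r_\pm\geq t$. Choose characters $\chi_1,\dots,\chi_r\in\{1,\sgn\}$ of $\G$ so that $\sgn$ occurs $r_-$ times in all, and $h$ times among the first $2h$. We let $\G$ act on $\bar P$ by
$$
 \g\cdot(E,F,(e_j))=(\g E,\g F,(\chi_j(\g)\,\g e_j)).
$$
This commutes with $T$, and by Lemma \ref{lem:domain} the group $\G\x T$ acts properly and cocompactly on $P$.

\begin{lem}\label{lem:stab}
The stabilizer in $\G$ of a point of $P$ is trivial or generated by an element of $\Sigma$.
\end{lem}

\begin{proof}
Let $\g\neq1$ fix $(E,F,e)\in P$. It has finite order, so it is diagonalizable on the fiber $\cW_E$, with eigenvalues $\chi_j(\g)$.

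Suppose that $\sgn\g=1$. Then $\g$ acts trivially on $\cW_E$, hence on $U/E$, so $\g-1$ has rank at most $m$ on $U$. For a non-trivial permutation this rank is at least $t>m$. Thus $\phi(\g)=1$, contradicting Lemma \ref{lem:group}(b). Therefore $\sgn$ is injective on the stabilizer. It follows that $\g$ is an involution, and that $\phi(\g)$ is a product of an odd number $q$ of disjoint transpositions.

The multiplicity of $-1$ for $\g$ on $V'\ox U$ is $t\big((d-1-v)q+v(\ell-q)\big)$. It differs by at most $dm$ from the multiplicity on $\cW_E$, which is $r_-$. By the definition of $r_-$,
$$
 t\,(q-1)(d-1-2v)\leq dm+c<t .
$$
Hence $q=1$, and $\g\in\Sigma$ by Lemma \ref{lem:group}(b).
\end{proof}

\begin{lem}\label{lem:conn}
The manifold $P$ and the fixed locus $P^\s$ are non-empty and $c$--connected, and $P^\s$ has codimension at least $c$ in $P$.
\end{lem}

\begin{proof}
We begin with $\bar P$, which is homotopy equivalent to the unitary frame bundle of $\cW$. Over $\Gr_a(\CC^b)$, the unitary frame bundle of the sum of the tautological bundle and a trivial bundle of rank $s$ is
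$$
 \big(\mathrm U(b)/\mathrm U(b-a)\big)\x_{\mathrm U(a)}\mathrm U(a+s).
$$
It fibers over the $2a$--connected space $\mathrm U(a)\backslash \mathrm U(a+s)$, with $2(b-a)$--connected fiber. By \eqref{eqn:split}, $\bar P$ is $c$--connected.

A point $(E,F,e)$ is fixed by $\s$ exactly when $E$ and $F$ are invariant and $\s$ acts on $F_j/F_{j-1}$ by $\chi_j(\s)$. Then $\dim\cW_\pm=r_\pm$, which by \eqref{eqn:split} means that $\dim E_\pm=c$. Thus $\bar P^\s$ lies over $\Gr_c(U_+)\x\Gr_c(U_-)$, and its fiber is the product of the spaces of pairs $(F,e)$ for $\cW_+$ and for $\cW_-$. Up to homotopy it is a product of two frame bundles as above, with $a=c$ and $b=\dim U_\pm\geq t$. So $\bar P^\s$ is $c$--connected. Its codimension is at least that of its base in $\Gr$, hence at least $c(t-c)\geq c$.

It remains to remove the bad points. According to whether $j\leq2h$ or $j>2h$, a bad point satisfies one of the conditions
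\begin{enumerate}
\item[(i)] $F_{2h}\cap(V\ox E)\neq0$,
\item[(ii)] $F_{2h}\subset(H\ox E)\oplus(V'\ox U/E)$ for some hyperplane $H\subset V$.
\end{enumerate}
These define closed algebraic subsets of $\bar P$, of codimension at least $r-2h-dm$ and $2h-d$ respectively.

On $\bar P^\s$ we have $F_{2h}=F_+\oplus F_-$, where $F_\pm$ are arbitrary subspaces of dimension $h$ of $\cW_\pm$. Condition (i) says that one of the $F_\pm$ meets $(V\ox E)_\pm$, and this has codimension at least $t-h-dm$. For fixed $H$, the subspace in (ii) does not contain both $\cW_+$ and $\cW_-$, so (ii) has codimension at least $h$. Letting $H$ vary, we get codimension at least $h-d$.

All four bounds are at least $c$. Hence the open sets $P\subset\bar P$ and $P^\s\subset\bar P^\s$ contain the complements of algebraic subsets of real codimension at least $2c>c+1$. By general position, they are $c$--connected.
\end{proof}

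By Lemma \ref{lem:stab} and properness, the loci $P^\g$, $\g\in\Sigma$, form a locally finite family of disjoint submanifolds. Their union $R$ is invariant under $\G\x T$. Blow up $P$ along $R$, and let $Y$ be the complement of the zero section in the line bundle of the exceptional divisor. Dividing the canonical section of this line bundle by the point of $Y$ gives a holomorphic function
$$
 \tau:Y\to\CC .
$$
Call $D=\tau^{-1}(0)$. We let $\G$ act on $Y$ by its natural action multiplied by $\sgn$ on the fibers. Then $\tau(\g y)=\sgn(\g)\tau(y)$, and
\begin{equation}\label{eqn:compl}
 Y-D\iso(P-R)\x\CC^* .
\end{equation}

Near a point of $P^\s$, take coordinates $(w,z)$ in which $\s(w,z)=(w,-z)$. Over this chart $Y$ has coordinates $(w,\tau,u)$, where $u$ is a non-zero vector and $z=\tau u$. The natural action of $\s$ changes the signs of $z$ and $u$, so the action we have chosen is
\begin{equation}\label{eqn:refl}
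 \s(w,\tau,u)=(w,-\tau,u).
\end{equation}
Thus $D$ is the disjoint union of the fixed loci $D^\g$, $\g\in\Sigma$, and $D^\g$ is the normal bundle of $P^\g$ with its zero section removed. The action of $\G$ is free off $D$. By \eqref{eqn:refl}, the quotient
$$
 M_0=Y/\G
$$
is a complex manifold, with coordinates $(w,\tau^2,u)$ along the image of $D$.

The torus $T'=T\x\CC^*=(\CC^*)^{r+1}$ acts holomorphically, properly and cocompactly on $M_0$. It acts in the same way on $S=(\CC^c-\{0\})^{r+1}$, by scalar multiplication on each factor. Embed $\CC^{r+1}$ in $T'\x T'$ by $\zeta\mapsto(\exp\zeta,\exp i\zeta)$, coordinate by coordinate. Taking absolute values maps this subgroup isomorphically onto $\RR_{>0}^{2r+2}$, so it is closed and cocompact. It therefore acts properly and cocompactly on $M_0\x S$. The action is free, since $\CC^{r+1}$ has no non-trivial compact subgroups. Hence
$$
 M=(M_0\x S)/\CC^{r+1}
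$$
is a compact complex manifold, and it is homotopy equivalent to $M_0\x S$.

\section{Rational homotopy type of the constructed manifold}

Since $S$ is $c$--connected, we only have to study $M_0$. The action of $\G$ on $Y$ is proper, and finite subgroups of $\G$ have contractible fixed sets in $X$. So there is an equivariant map $\psi:Y\to X$. It induces a map $M_0\to X/\G\simeq K$.

\begin{lem}\label{lem:pi1}
The spaces $Y/\Delta$ and $X/\Delta$ are the universal covers of $M_0$ and $X/\G$. The map $M_0\to X/\G$ induces an isomorphism of fundamental groups.
\end{lem}

\begin{proof}
By Lemma \ref{lem:conn} and general position, $P-R$ is $c$--connected. So by \eqref{eqn:compl}, $\pi_1(Y)$ is generated by a circle in the factor $\CC^*$. In the coordinates $(w,\tau,u)$ this circle has the form $(w,e^{i\vartheta},e^{-i\vartheta}z)$. It is contractible there, because $\tau$ may vanish and $u$ ranges over a punctured vector space of complex dimension at least $2$. Thus $Y$ is simply connected.

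The group $\Delta$ is generated by elements having fixed points, both on $Y$ and on $X$. By Armstrong's theorem \cite{Ar}, $Y/\Delta$ and $X/\Delta$ are simply connected. By Lemmas \ref{lem:group}(d) and \ref{lem:stab}, $\Delta$ contains all the stabilizers, so $\G/\Delta$ acts freely and properly on both quotients. The map between them is equivariant, and the result follows.
\end{proof}

From now on cohomology has rational coefficients. We write $H^*_\Delta$ for Borel equivariant cohomology, and $H^*(\Delta)$ for that of a point. For a proper action, $H^*_\Delta$ is the cohomology of the quotient. In particular $H^*(X/\Delta)=H^*(\Delta)$.

\begin{lem}\label{lem:sing}
The natural map $H^j(\Delta)\to H^j_\Delta(D)$ is an isomorphism for $j\leq c$.
\end{lem}

\begin{proof}
View $\Sigma$ as a discrete $\Delta$--space under conjugation. The equivariant map $D\to\Sigma$ has fibers $D^\g$, which are $c$--connected by Lemma \ref{lem:conn}. So $H^j_\Delta(\Sigma)\iso H^j_\Delta(D)$ for $j\leq c$.

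Now consider $X^\sharp=\{(\g,x)\in\Sigma\x X\mid\g x=x\}$. The projection $X^\sharp\to\Sigma$ has contractible fibers, so $H^*_\Delta(\Sigma)\iso H^*(X^\sharp/\Delta)$. The fiber of $X^\sharp/\Delta\to X/\Delta$ over the orbit of $x$ is the set of $\Delta_x$--conjugacy classes in $\Sigma\cap\G_x$. By Lemma \ref{lem:group}(c) and (d), it is a single point. Hence $X^\sharp/\Delta\to X/\Delta$ is an isomorphism of cell complexes, and $H^*(\Delta)\to H^*_\Delta(\Sigma)$ is an isomorphism.
\end{proof}

\begin{lem}\label{lem:coh}
The map $\psi$ induces isomorphisms $H^j(X/\Delta)\iso H^j(Y/\Delta)$ for $j\leq c$.
\end{lem}

\begin{proof}
We must show that $H^j(\Delta)\to H^j_\Delta(Y)$ is an isomorphism for $j\leq c$. The function $\tau^2:Y-D\to\CC^*$ is invariant. Let $\theta\in H^1_\Delta(Y-D)$ be the pull-back of the generator of $H^1(\CC^*)$. Since $P-R$ is $c$--connected, \eqref{eqn:compl} and the Leray--Hirsch theorem give
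$$
 H^j_\Delta(Y-D)=H^j(\Delta)\oplus H^{j-1}(\Delta)\,\theta,\qquad j\leq c .
$$
Consider the Gysin sequence of the invariant divisor $D$,
$$
 H^{j-1}_\Delta(Y-D)\xrightarrow{\ \rho\ }H^{j-2}_\Delta(D)\to H^j_\Delta(Y)\to H^j_\Delta(Y-D)\xrightarrow{\ \rho\ }H^{j-1}_\Delta(D).
$$
The residue map $\rho$ is $H^*(\Delta)$--linear. It vanishes on $H^*(\Delta)$, and $\rho(\theta)=\pm2$ because $\tau$ vanishes transversally along $D$. By Lemma \ref{lem:sing}, $\rho$ maps $H^{j-1}(\Delta)\,\theta$ isomorphically onto $H^{j-1}_\Delta(D)$ for $j\leq c$. So the first $\rho$ in the sequence is surjective, and the second has kernel $H^j(\Delta)$. This proves the lemma.
\end{proof}

Let $f$ be the composition $M\simeq M_0\x S\to M_0\to K$. By Lemmas \ref{lem:pi1} and \ref{lem:coh}, it induces an isomorphism on $\pi_1$, and its lift to the universal covers induces isomorphisms on rational homology up to degree $c=k+1$. The Whitehead--Serre theorem and the spectral sequence of the coverings now give our main result.

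\begin{thm}\label{thm:main}
Let $K$ be a finite connected complex and let $k\geq2$. There are a compact connected complex manifold $M$ and a map $f:M\to K$ inducing isomorphisms
$$
 \pi_1(M)\iso\pi_1(K),\qquad \pi_j(M)\ox\QQ\iso\pi_j(K)\ox\QQ\quad(2\leq j\leq k),
$$
and $H^j(K;\QQ)\iso H^j(M;\QQ)$ for $j\leq k$.
\end{thm}

\section{The simply connected case}

If $\cM$ is a minimal algebra, let $\cM(k)$ be the subalgebra generated by the elements of degree at most $k$. We write $\cM_M$ for the rational minimal model of $M$.

\begin{cor}\label{cor:model}
Let $k\geq2$.
\begin{enumerate}
\item[(a)] For every minimal algebra $\cM$ of finite type over $\QQ$ with $\cM^1=0$, there is a simply connected compact complex manifold $M$ with $\cM_M(k)\iso\cM(k)$.
\item[(b)] For every finite dimensional graded commutative algebra $H$ with $H^0=\QQ$, $H^1=0$ and $H^{>k}=0$, there is a simply connected compact complex manifold $M$ with $H^*(M;\QQ)/H^{>k}(M;\QQ)\iso H$.
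\end{enumerate}
\end{cor}

\begin{proof}
By \cite{Su}, $\cM$ is the minimal model of a simply connected complex with finite skeleta. Apply Theorem \ref{thm:main} to its $(k+2)$--skeleton. Then $f$ induces an equivalence of the $k$-th rational Postnikov sections, which is (a). For (b), do the same with the minimal model of $(H,0)$.
\end{proof}

For instance, take for $K$ one of the manifolds of \cite{FM1}, or any finite simply connected complex with a non-trivial Massey product of any order, and let $k$ be large. Then $M$ is a simply connected complex manifold with the same Massey product. We can also violate a condition much weaker than formality.

\begin{cor}
There are simply connected compact complex manifolds which are not rationally homotopy equivalent to any simply connected smooth complex algebraic variety, compact or not.
\end{cor}

\begin{proof}
Arkowitz and Lupton \cite[Example 5.1]{AL} found a non-trivial finitely generated minimal algebra $\cM$, with $\cM^1=0$, which has only finitely many homotopy classes of endomorphisms. Take $k$ with $\cM(k)=\cM$, and let $M$ be given by Corollary \ref{cor:model}(a).

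By Morgan \cite{Mo}, the rational minimal model of a simply connected smooth variety has an additional grading, preserved by the differential, in which all generators have positive weight. Suppose that $\cM_M$ has such a grading. For $\lambda\in\QQ^*$, multiplication by $\lambda^w$ in weight $w$ is an automorphism, and it preserves $\cM_M(k)\iso\cM$. These automorphisms induce infinitely many different maps on $H^*(\cM)$, which is a contradiction.
\end{proof}

Rational coefficients are needed when we identify $H^*_\Delta$ with the cohomology of the quotient. Over $\ZZ$ this step fails, since the finite stabilizers of the action on $X$ contribute torsion. We therefore leave open whether $f$ can be chosen $k$--connected. Nor does the construction decide which simply connected rational homotopy types occur in a given complex dimension, because $r$, and with it the dimension of $M$, depends on $K$ and grows with $k$.

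\begin{thebibliography}{99}

\bibitem{AL} M. Arkowitz, G. Lupton, Rational obstruction theory and rational homotopy sets, {\it Math. Z.\/} {\bf 235} (2000), 525--539.

\bibitem{Ar} M.A. Armstrong, The fundamental group of the orbit space of a discontinuous group, {\it Proc. Cambridge Philos. Soc.\/} {\bf 64} (1968), 299--301.

\bibitem{Ba} Y. Bazaikin, A compact nonformal manifold with holonomy Spin(7), Preprint {\tt arXiv:2611.29751}.

\bibitem{BPS} J. Bochi, R. Potrie, A. Sambarino, Anosov representations and dominated splittings, {\it J. Eur. Math. Soc.\/} {\bf 21} (2019), 3343--3414.

\bibitem{CE} E. Calabi, B. Eckmann, A class of compact, complex manifolds which are not algebraic, {\it Ann. of Math.\/} {\bf 58} (1953), 494--500.

\bibitem{Da} M.W. Davis, {\em The geometry and topology of Coxeter groups,\/} Princeton University Press, 2008.

\bibitem{DGMS} P. Deligne, P. Griffiths, J. Morgan, D. Sullivan, Real homotopy theory of K\"ahler manifolds, {\it Invent. Math.\/} {\bf 29} (1975), 245--274.

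\bibitem{DS} G. Denham, A.I. Suciu, Moment-angle complexes, monomial ideals and Massey products, {\it Pure Appl. Math. Q.\/} {\bf 3} (2007), 25--60.

\bibitem{DFWZ} S. Douba, B. Fl\'echelles, T. Weisman, F. Zhu, Cubulated hyperbolic groups admit Anosov representations, {\it Geom. Topol.\/} {\bf 29} (2025).

\bibitem{DuS} D. Dumas, A. Sanders, Geometry of compact complex manifolds associated to generalized quasi-Fuchsian representations, {\it Geom. Topol.\/} {\bf 24} (2020), 1615--1693.

\bibitem{FM1} M. Fern\'andez, V. Mu\~noz, On non-formal simply connected manifolds, {\it Topology Appl.\/} {\bf 135} (2004), 111--117.

\bibitem{FM2} M. Fern\'andez, V. Mu\~noz, An $8$-dimensional nonformal, simply connected, symplectic manifold, {\it Ann. of Math.\/} {\bf 167} (2008), 1045--1054.

\bibitem{GW} O. Guichard, A. Wienhard, Anosov representations: domains of discontinuity and applications, {\it Invent. Math.\/} {\bf 190} (2012), 357--438.

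\bibitem{JS} T. Januszkiewicz, J. \'Swi\c{a}tkowski, Simplicial nonpositive curvature, {\it Publ. Math. IH\'ES\/} {\bf 104} (2006), 1--85.

\bibitem{KLP} M. Kapovich, B. Leeb, J. Porti, Dynamics on flag manifolds: domains of proper discontinuity and cocompactness, {\it Geom. Topol.\/} {\bf 22} (2018), 157--234.

\bibitem{LN} I.J. Leary, B.E.A. Nucinkis, Every CW-complex is a classifying space for proper bundles, {\it Topology\/} {\bf 40} (2001), 539--550.

\bibitem{MM} L. Mart\'{\i}n-Merch\'an, Compact holonomy $G_2$ manifolds need not be formal, Preprint, 2024.

\bibitem{Mi} A. Milivojevi\'c, On the characterization of rational homotopy types and Chern classes of closed almost complex manifolds, {\it Complex Manifolds\/} {\bf 9} (2022), 138--169.

\bibitem{Mo} J.W. Morgan, The algebraic topology of smooth algebraic varieties, {\it Publ. Math. IH\'ES\/} {\bf 48} (1978), 137--204.

\bibitem{Ot} M. Otto, Highly acyclic groups, hypergraph covers, and the guarded fragment, {\it J. ACM\/} {\bf 59} (2012), Article 5.

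\bibitem{PP} D. Panov, A. Petrunin, Telescopic actions, {\it Geom. Funct. Anal.\/} {\bf 22} (2012), 1814--1831.

\bibitem{RO} \'A.D. R\'{\i}os Ortiz, Bogomolov--Guan manifolds are not formal, Preprint {\tt arXiv:2609.26768}.

\bibitem{Su} D. Sullivan, Infinitesimal computations in topology, {\it Publ. Math. IH\'ES\/} {\bf 47} (1977), 269--331.

\bibitem{Ta} C.H. Taubes, The existence of anti-self-dual conformal structures, {\it J. Differential Geom.\/} {\bf 36} (1992), 163--253.

\end{thebibliography}
\end{document}
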